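# Differential Rigidity of Higher Rank Abelian Anosov Actions within a Topological Class

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\rho$ be an algebraic Anosov action of $\mathbb R^k$ without rank one factors. We show that every topological orbit equivalence between $\rho$ and an Anosov action or foliation of class $C^r$, $r>1$, is transversally $C^s$ for all $s<r$. It is transversally $C^r$ when $r$ avoids a discrete set. The second action need not be close to $\rho$, and $\rho$ may have Jordan blocks. This gives local rigidity for all such $\rho$, rigidity of Weyl chamber flows in their whole topological class, and global rigidity of $C^{1+\text{Hölder}}$ Anosov $\mathbb Z^k$-actions on infranilmanifolds. For $r=1$ local rigidity fails. The proof replaces normal forms by a quantitative approximation argument.

## 1 Introduction

An Anosov diffeomorphism or flow is stable topologically but not differentiably. The homeomorphism relating it to a perturbation is Hölder continuous, and the eigenvalues at periodic orbits usually prevent it from being smooth. For actions of $\mathbb Z^k$ and $\mathbb R^k$ with $k\ge2$ the picture changes, as Katok and Lewis [KL] showed for certain actions on tori. The basic general result is due to Katok and Spatzier [KS97, Theorem 1]. If an algebraic Anosov action has semisimple linear part and satisfies an ergodicity condition along the Lyapunov hyperplanes, then every nearby $C^\infty$ foliation is $C^\infty$-equivalent to its orbit foliation.

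That theorem has three restrictions: it is local, it excludes Jordan blocks, and it needs many derivatives. For Weyl chamber flows, [KS97] obtains a $C^1$ equivalence from a $C^4$ or $C^6$ perturbation, and leaves the optimal regularity open.

Later work removed the first two restrictions for $\mathbb Z^k$-actions. Einsiedler and Fisher [EF] allowed Jordan blocks on tori. Following [RH] and [FKS], Rodriguez Hertz and Wang [RW] proved that a $C^\infty$ action on an infranilmanifold, with one Anosov element and no rank one factor, is smoothly conjugate to an affine action. For $\mathbb R^k$-actions there are classification theorems [SV, DSVX], which require a dense set of Anosov elements and further hypotheses on the coarse Lyapunov foliations. Vinhage [V] showed that the absence of smooth rank one factors does not by itself make an Anosov $\mathbb R^k$-action algebraic.

In this paper we remove all three restrictions, for every algebraic Anosov action without rank one factors (Theorem 1). To our knowledge the global statement is new for Weyl chamber flows even in class $C^\infty$, and the statement for all $r>1$ is new even on tori. The condition $r>1$ is sharp (Proposition 5).

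We use the following terminology. A foliation $\mathcal R$ of a compact manifold $X$ is $C^r$ if it has a $C^r$ foliated atlas. Here $r$ is real or $\infty$, and non-integer values refer to Hölder classes. Call $\mathcal R$ *Anosov* if there is a continuous flow on $X$, with orbits contained in leaves, along which the linear holonomy is a uniformly hyperbolic cocycle on $TX/T\mathcal R$. The orbit foliation of a locally free $\mathbb R^k$-action with one normally hyperbolic element is Anosov. An *orbit equivalence* between two foliations is a homeomorphism taking leaves onto leaves. It is *transversally $C^s$* if the maps it induces between small transversals are $C^s$ diffeomorphisms.

Three ideas in the proof come from earlier work. The use of recurrence along a Lyapunov hyperplane to reproduce translations of a leaf is from [KS97]. Playing an exponential rate of mixing against subexponential growth of derivatives is from [FKS]. Projecting a stable leaf to one coarse Lyapunov group, and proving that the projection is a submersion, is from [RW]. Our proofs of smoothness and nondegeneracy of this projection are different. They use no cohomological equation, distributions or Pesin theory, and they apply on any homogeneous space.

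We do not address the existence of an orbit equivalence, which is the remaining content of the Katok–Spatzier classification problem. We also do not know whether the Anosov assumption on $\mathcal R$ can be dropped from Theorem 1.

## 2 Anosov actions without rank one factors

### 2.1 The main results

Let $H$ be a connected Lie group and $\Lambda$ a cocompact lattice. Let $\mathfrak a\cong\mathbb R^k$ be an abelian subalgebra of $\mathfrak h$, and let $K$ be a compact subgroup centralizing $A=\exp\mathfrak a$. An *algebraic action* $\rho$ is the action of $\mathfrak a$ by left translations on $M=K\backslash H/\Lambda$, or on a manifold $M$ finitely covered by this space. Its orbit foliation is denoted by $\mathcal O$.

Grouping the generalized eigenspaces of $\operatorname{ad}\mathfrak a$ by the real parts of the eigenvalues gives
$$\mathfrak h=\bigoplus_{\lambda\in\mathfrak a^*}\mathfrak h_\lambda .$$
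The nonzero $\lambda$ which occur are the *Lyapunov exponents*. A locally free algebraic action is Anosov when $\mathfrak h_0=\mathfrak a+\mathfrak k$.

If $D\supset\Lambda$ is a closed subgroup, the *exponents of the factor* $H/D$ are the $\lambda\neq0$ for which $\exp\mathfrak h_\lambda$ acts nontrivially on $H/D$. We call $H/D$ a *rank one factor* if its exponents span a line.

Call a finite $r$ *exceptional* if it is an integer or if $\mu=r\lambda$ for two Lyapunov exponents $\lambda,\mu$. Given $r\in(1,\infty]$, call $s>1$ *admissible* if $s<r$, or if $s=r$ and $r$ is not exceptional.

**Theorem 1.** *Let $\rho$ be an algebraic Anosov action of $\mathbb R^k$ without rank one factors. Let $\mathcal R$ be an Anosov foliation of class $C^r$, $1<r\le\infty$, on a compact manifold $X$. Then every orbit equivalence $\phi:M\to X$ from $\mathcal O$ to $\mathcal R$ is transversally $C^s$ for every admissible $s$.*

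The hypotheses of [KS97, Theorem 1] imply that there is no rank one factor (Section 2.3.4). The hypothesis cannot simply be omitted, as products of Anosov flows show. For Weyl chamber flows the only exceptional values $r>1$ are the integers.

**Corollary 2.** *Let $\rho$ be as in Theorem 1. Let $\mathcal R$ be the orbit foliation of a $C^r$ action sufficiently $C^1$-close to $\rho$, or a $C^r$ foliation whose tangent distribution is sufficiently $C^1$-close to $T\mathcal O$. Then $\mathcal O$ is carried to $\mathcal R$ by a diffeomorphism which is $C^0$-close to the identity and is $C^s$ for every admissible $s$.*

This covers actions with Jordan blocks which are not suspensions. For instance, take $H=G\ltimes\mathfrak g$ with $G=SL(3,\mathbb R)$, a lattice coming from a rational division algebra, and $\mathfrak a$ the sum of the two copies of the diagonal subalgebra.

**Corollary 3.** *Let $\alpha$ be a $C^r$ action of $\mathbb Z^k$ on an infranilmanifold, $r>1$, containing an Anosov diffeomorphism. Suppose that its linearization has no rank one factor in the sense of [RW]. Then $\alpha$ is $C^s$-conjugate to an affine action for every admissible $s$.*

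**Corollary 4.** *Let $\rho$ be a standard Anosov $\mathbb R^k$-action in the sense of [KS94] without rank one factors, for example the Weyl chamber flow of a simple group of real rank at least two. Let $\alpha$ be a $C^r$ Anosov action of $\mathbb R^k$, $r>1$, which is topologically orbit equivalent to $\rho$. Then, up to an automorphism of $\mathbb R^k$, $\alpha$ is $C^s$-conjugate to $\rho$ for every admissible $s$.*

The next statement applies, for example, to the units of a totally real cubic field acting on $\mathbb T^3$.

**Proposition 5.** *Let $\rho$ be a faithful action of $\mathbb Z^k$ by automorphisms of $\mathbb T^d$, diagonalizable over $\mathbb R$ and containing an Anosov element.*

*(a) There are $C^1$ actions arbitrarily $C^1$-close to $\rho$ which are not $C^1$-conjugate to $\rho$.*

*(b) There are $C^\infty$ actions converging to $\rho$ in $C^1$ whose conjugacies to $\rho$ converge to the identity in $C^0$ but not in $C^1$.*

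Part (b) explains why we claim only $C^0$-closeness in Corollary 2. It also shows that the $C^1$-closeness stated in [KS97, Corollary 4] needs more than $C^1$-smallness of the perturbation.

### 2.2 Proof of Theorem 1

Here is the plan. The images under $\phi$ of the stable and unstable leaves of one element of $A$ are smooth. Project such a leaf to the coarse Lyapunov group of an extreme exponent $\chi$. Holonomies along $\ker\chi$ have subexponentially growing derivatives, and in time $O(\log(1/\eta))$ they spread an $\eta$-ball $\eta$-densely. Averaging these holonomies approximates the projection, up to a power of $\eta$, by a map of $C^s$ norm $\eta^{-\varepsilon}$. This forces the projection to be smooth. Its fibers are then smooth leaves with fewer exponents, and we repeat the argument.

#### 2.2.1 Preliminaries

Put $Y=H/\Lambda$, with the metric induced by a right invariant metric on $H$, and let $p:Y\to M$ be the projection. Let $\mathfrak m=\bigoplus_{\lambda\ne0}\mathfrak h_\lambda$ and $d=\dim\mathfrak m$. Let $Z$ be the connected subgroup with Lie algebra $\mathfrak h_0$. It centralizes $A$, and its orbits project onto the leaves of $\mathcal O$. Let $Q$ be the subgroup generated by $\exp\mathfrak m$; it is normal.

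We may pass to the universal cover of $H$. We may then divide by its largest compact connected semisimple normal subgroup, whose Lie algebra lies in $[\mathfrak h_0,\mathfrak h_0]\subset\mathfrak k$. So we assume that $H$ is simply connected and has no such subgroup. The algebra $\mathfrak h_0$ is still a sum of an abelian and a compact semisimple algebra.

The absence of rank one factors is used only through the next proposition, which is proved in Section 3. A set is *$\eta$-dense in* $E$ if it meets $B(y,\eta)$ for every $y\in E$.

**Proposition 6.** *Suppose that $\rho$ has no rank one factor, and that the Lyapunov exponents vanishing at $a\in\mathfrak a$ lie on one line. Then there are $\kappa>1$ and a compact set $Z_0\subset Z$ with the following property. For all $x,z\in Y$ and all small $\eta>0$ there is*
$$b=e\exp(ta),\qquad e\in Z_0,\qquad \log(1/\eta)\le t\le\kappa\log(1/\eta),$$
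*such that $b\,B(x,\eta)$ is $\eta$-dense in $Qz$.*

A family of maps is *uniformly $C^s$* if its members are defined on balls of a fixed radius and have bounded $C^s$ norms. For local diffeomorphisms we require the same of the inverses. The letters $c,C,q,\theta$ denote positive constants independent of base points.

We use two standard criteria, valid with uniform bounds for non-integer $s$.

* **Campanato [Ca].** Suppose that on every small ball of radius $\delta$ a function is within $C\delta^s$ of a polynomial of degree less than $s$. Then it is $C^s$.
* **Journé [J].** A function which is uniformly $C^s$ along two transverse foliations with uniformly smooth leaves is $C^s$.

#### 2.2.2 Regularity of the orbit equivalence

**Step 1: Local models and Hölder continuity.** Fix a finite foliated atlas of $\mathcal R$. For $x\in Y$ choose a chart containing a ball of fixed radius about $\phi p(x)$. Let $\tau_x$ be its transverse coordinate, translated to vanish at $\phi p(x)$. Put
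$$h_x(v)=\tau_x\,\phi\, p(\exp(v)x),\qquad v\in\mathfrak m\text{ small}.$$
These are local homeomorphisms $(\mathfrak m,0)\to(\mathbb R^d,0)$, equicontinuous together with their inverses. We must show that they are $C^s$ diffeomorphisms.

For $b$ in a compact subset of $Z$, and for $g\in H$ near the identity,
$$h_{bx}\circ\operatorname{Ad}b=P\circ h_x,\qquad h_{gx}=P'\circ h_x\circ\Phi_g. \tag{1}$$
Here $P$ is a holonomy map of $\mathcal R$ and $P'$ is a change of chart. Both are uniformly $C^r$ local diffeomorphisms. The analytic map $\Phi_g$ is defined locally by $\exp(v)g\in Z\exp(\Phi_gv)$, and it differs from the identity by $O(\operatorname{dist}(g,1))$.

Pull back by $\phi$ the flow in the definition of an Anosov foliation. Its orbit through $p(x)$ has the form $p(\exp(a_x(t))x)$, where $a_x(t)\in\mathfrak a$ is a continuous cocycle. Let $x_n=\exp(a_x(n))x$. By (1), the maps $h_{x_n}$ conjugate the linear cocycle $T^n=\operatorname{Ad}\exp a_x(n)$ on $\mathfrak m$ to a uniformly hyperbolic sequence of $C^r$ maps. By the Hadamard–Perron theorem this sequence has uniformly $C^r$ stable and unstable discs. They consist of the points whose forward, respectively backward, orbits stay small, and these orbits converge to $0$ uniformly.

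Let $S(x)\subset\mathfrak m$ be the subspace of vectors with bounded forward orbit. A small multiple of such a vector is sent into the stable disc. Hence there is $n_0$, independent of $x$, with
$$\sup_{n\ge n_0}|T^nv|\le\tfrac12\sup_{n\ge0}|T^nv|\qquad(v\in S(x)).$$
So $S(x)$ is contracted uniformly and exponentially, and near $0$ the map $h_x$ identifies it with the stable disc. Define $U(x)$ in the same way for negative time. The two discs meet only at $0$ and have complementary dimensions. By invariance of domain, $\mathfrak m=S(x)\oplus U(x)$.

Both subspaces are $\operatorname{Ad}A$-invariant. On $\mathfrak h_\lambda$ the map $T^n$ equals $e^{\lambda(a_x(n))}$ times a map of polynomially bounded norm and inverse norm. So each $\mathfrak h_\lambda$ lies in $S(x)$ or in $U(x)$. By connectedness of $Y$, the alternative does not depend on $x$. Taking $a_0=a_x(n)$ with $n$ large, we see that $S(x)$ and $U(x)$ correspond to the sets of exponents
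$$\Sigma^-=\{\lambda:\lambda(a_0)<0\},\qquad \Sigma^+=\{\lambda:\lambda(a_0)>0\},$$
and that these two sets contain all exponents.

On either side of the conjugacy, a point of norm $\delta$ has a small orbit for $|n|\le c\log(1/\delta)$. A point whose orbit is small for $|n|\le n_1$ has norm $O(e^{-cn_1})$. Together with (1), this shows that $h_x$ and $h_x^{-1}$ are uniformly $\theta$-Hölder.

**Step 2: Regular sets of exponents.** Consider a set $\Sigma$ of exponents which lies in an open half-space and contains every exponent in the convex cone it spans. Then $\mathfrak l=\bigoplus_{\lambda\in\Sigma}\mathfrak h_\lambda$ is a nilpotent subalgebra, of dimension $m$ say. We identify it with its group by the exponential map and write $n\cdot w$ for the product.

Let $s\in(1,r)$ be a non-integer. Call $\Sigma$ *$s$-regular* if there are uniformly $C^s$ local diffeomorphisms $\Theta_x$ of $(\mathbb R^d,0)$ such that, for $v$ in a fixed neighborhood of $0$,
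$$v\in\mathfrak l\iff\Theta_xh_x(v)\in\mathbb R^m\times\{0\}.$$
By Step 1, $\Sigma^-$ and $\Sigma^+$ are $s$-regular.

Let $\Sigma$ be $s$-regular and put $k_x=\Theta_xh_x|_{\mathfrak l}$. These are uniformly bi-Hölder local homeomorphisms $(\mathfrak l,0)\to(\mathbb R^m,0)$. For $b$ in a compact subset of $Z$ and small $n,w\in\mathfrak l$, (1) gives
$$k_{bx}(\operatorname{Ad}b\;n)=P(k_x(n)),\qquad k_{wx}(n)=P'(k_x(n\cdot w)), \tag{2}$$
where $P,P'$ are now uniformly $C^s$ local diffeomorphisms of $\mathbb R^m$.

If $\operatorname{dist}(x,x')\le\eta$, there is also a uniformly $C^s$ map $J$ with
$$k_{x'}(n)=J(k_x(n))+O(\eta^\theta). \tag{3}$$
Indeed, take $P'$ from (1), restrict $\Theta_{x'}P'\Theta_x^{-1}$ to $\mathbb R^m$, and project to $\mathbb R^m$. The error comes from omitting $\Phi_g$.

Let $\chi\in\Sigma$ span an extreme ray of the cone of $\Sigma$, and let $\Sigma'$ consist of the elements of $\Sigma$ off this ray. Write $\mathfrak l=\mathfrak l_\chi\oplus\mathfrak l'$ accordingly. Choose $a\in\ker\chi$ on which all of $\Sigma'$ is negative, and on which no exponent outside $\mathbb R\chi$ vanishes. Then $\mathfrak l'$ is an ideal, and the linear projection $\pi:\mathfrak l\to\mathfrak l_\chi$ is a group homomorphism. Put
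$$f_x=\pi\circ k_x^{-1}.$$

**Lemma 7.** *For every non-integer $s'\in(1,s)$, the maps $f_x$ are uniformly $C^{s'}$, and $Df_x(0)$ has a uniformly bounded right inverse. Consequently $\Sigma'$ is $s'$-regular.*

The last assertion follows from the first by the implicit function theorem, since $f_x^{-1}(0)=k_x(\mathfrak l')$. The first is proved in Steps 3–5.

**Step 3: Subexponential growth.** Let $b=e\exp(ta)$ with $e\in Z_0$ and $t\ge1$. The norms of $\operatorname{Ad}b$ on $\mathfrak l$ and of $\operatorname{Ad}b^{-1}$ on $\mathfrak l_\chi$ are polynomial in $t$, while the norm of $\operatorname{Ad}b$ on $\mathfrak l'$ is $O(e^{-ct})$. Therefore
$$F_{x,b}=k_{bx}\circ\operatorname{Ad}b\circ k_x^{-1}$$
is defined on a ball of radius $ct^{-q}$. On that ball it is a composition of $O(t)$ maps $P$ from (2). We claim that for every $\varepsilon>0$,
$$\|F_{x,b}\|_{C^s}\le C_\varepsilon e^{\varepsilon t}. \tag{4}$$

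It suffices to treat $F_{x,j}=F_{x,\exp(ja)}$ for integers $j$. The sequence $D_j=\sup_x\|DF_{x,j}(0)\|$ is submultiplicative. Let $\gamma=\inf j^{-1}\log D_j$, and suppose that $\gamma>0$.

By the second formula in (2), the derivative at any point of the ball is a derivative at $0$ for another base point, up to bounded factors. So it is $O(e^{(\gamma+\varepsilon)j})$, and the same bound holds for all partial compositions. Put $\beta=\min(1,s-1)$. Telescoping the product of derivatives shows that the $\beta$-Hölder constant of $DF_{x,j}$ is at most
$$C\sum_{i<j}e^{(\gamma+\varepsilon)(j-i)}e^{(1+\beta)(\gamma+\varepsilon)i}\le Ce^{(1+\beta)(\gamma+2\varepsilon)j}.$$

Choose $x$ and a unit vector $u$ with $|DF_{x,j}(0)u|\ge e^{\gamma j}/2$. Put $y=e^{-(\gamma+5\varepsilon/\beta)j}u$. For large $j$ the linear term in Taylor's formula dominates, so
$$|F_{x,j}(y)|\ge\tfrac14e^{-5\varepsilon j/\beta}.$$
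On the other hand, the Hölder property of $k_x^{\pm1}$ gives $|F_{x,j}(y)|\le Cj^qe^{-\theta^2\gamma j}$. For small $\varepsilon$ this is a contradiction.

Thus $\gamma\le0$, and all partial compositions have derivative $O(e^{\varepsilon j})$. The higher order chain rule, applied inductively on the order, now bounds the $C^s$ norm by $Ce^{C'\varepsilon j}$, with $C'$ depending only on $s$. This proves (4).

**Step 4: Smoothness of the projection.** Fix $z\in Y$. Let $\omega$ be a smooth probability density on $\mathfrak l_\chi$, supported near $0$. For a continuous map $u:\mathbb R^m\to\mathfrak l_\chi$ and small $n\in\mathfrak l_\chi$, set
$$\Psi(n)=\int u(k_z(n\cdot w))\,\omega(w)\,dw=\int u(k_z(w))\,\omega(n^{-1}\cdot w)\,dw .$$
The second expression shows that $\Psi$ is $C^\infty$, and that it depends continuously in $C^1$ on $u\in C^0$.

If $u=f_z$ near $0$, then $\Psi(n)=\int(n\cdot w)\,\omega(w)\,dw$. This map has invertible derivative at $0$ once $\omega$ is concentrated enough. Approximating $f_z$ uniformly, we fix a **smooth** $u$ for which $\Psi$ is a local diffeomorphism at $0$.

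Now take $x\in Y$ and a small $\delta>0$. Put $\eta=\delta^{\sigma}$, with $\sigma$ to be chosen below. Let $b$ be given by Proposition 6 for $x,z,\eta$. For each $w\in\operatorname{supp}\omega$ choose $x_w\in B(x,\eta)$ with $bx_w\in B(wz,\eta)$. Define
$$g_w=u\circ P_w\circ J'_w\circ F_{x_w,b}\circ J_w .$$
Here $J_w$ and $J_w'$ are the maps (3) for the pairs $(x,x_w)$ and $(bx_w,wz)$. The map $P_w$ is given by (2), and satisfies $P_wk_{wz}(n)=k_z(n\cdot w)$.

Since $t=O(\log(1/\delta))$, the map $g_w$ is defined on $B(0,\delta)$. By (4) its $C^s$ norm is at most $C_\varepsilon e^{C'\varepsilon t}$.

Follow a point $y=k_x(n)\in B(0,\delta)$ through the composition. Using (3) and (4) we get
$$g_w(y)=u\big(k_z((\operatorname{Ad}b\;n)\cdot w)\big)+O(e^{\varepsilon t}\eta^\theta).$$
Moreover $\operatorname{Ad}b\;n=\operatorname{Ad}b\;\pi n+O(e^{-ct})$, and $\log(1/\eta)\le t\le\kappa\log(1/\eta)$. So for $\varepsilon\le\theta/(2\kappa)$,
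$$g_w(y)=u\big(k_z((\operatorname{Ad}b\,f_x(y))\cdot w)\big)+O(\eta^{\theta_1}),$$
where $\theta_1\in(0,\theta)$ depends on neither $\varepsilon$ nor $\sigma$.

Let $g$ be the average of the $g_w$ with respect to $\omega$. To avoid questions of measurability, use a Riemann sum of mesh $\eta$. Then $g=\Psi(\operatorname{Ad}b\,f_x)+O(\eta^{\theta_1})$ on $B(0,\delta)$, and therefore
$$f_x=\operatorname{Ad}b^{-1}\circ\Psi^{-1}\circ g+O(t^q\eta^{\theta_1}).$$

Take $\sigma=(s+1)/\theta_1$. Then on $B(0,\delta)$ the map $f_x$ is within $O(\delta^s)$ of a map of $C^s$ norm $O(\delta^{-C''\varepsilon})$, with $C''$ independent of $\varepsilon$.

The same holds on balls centered at any nearby point $k_x(w)$. Indeed, (2) gives
$$f_x(y)=f_{wx}(P'y)\cdot\pi(w),\qquad P'k_x(w)=0. \tag{5}$$
Passing to Taylor polynomials gives polynomial approximations with error $O(\delta^{s-C''\varepsilon})$. As $\varepsilon$ is arbitrary, Campanato's criterion shows that the $f_x$ are uniformly $C^{s'}$ for all $s'<s$.

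**Step 5: Nondegeneracy.** Let $j(x)=\min|\xi\circ Df_x(0)|$, the minimum being over unit covectors $\xi$ on $\mathfrak l_\chi$. We need a positive lower bound for $j$.

The map $f_x$ is open. Near a point where $Df_x$ has maximal rank, the rank is constant, so by the rank theorem it is full. By (5), $j(x_0)>0$ for some $x_0$.

The identity $f_x=\operatorname{Ad}b^{-1}\circ f_{bx}\circ F_{x,b}$ and (4) give
$$j(x)\le C_\varepsilon e^{\varepsilon t}j(bx).$$
If $\operatorname{dist}(x,x')\le\eta$, then $f_x-f_{x'}\circ J$ is $O(\eta^\theta)$ in $C^0$ by (3), and it is bounded in $C^{s'}$. By interpolation its derivative is bounded by a positive power of $\eta$. Since $J(0)=O(\eta^\theta)$, there is $\theta_2>0$ with
$$j(x)\le Cj(x')+C\eta^{\theta_2}.$$

Given any $z$, Proposition 6 provides $x'\in B(x_0,\eta)$ with $bx'\in B(z,\eta)$. Combine the two inequalities along $x_0,x',bx',z$, with $\varepsilon=\theta_2/(2\kappa)$:
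$$j(x_0)\le C\eta^{-\theta_2/2}j(z)+C\eta^{\theta_2/2}.$$
Fix $\eta$ so that the last term is less than $j(x_0)/2$. This bounds $j(z)$ from below, independently of $z$, and proves Lemma 7.

**Step 6: Global smoothness.** Fix an exponent $\chi$, and start from whichever of $\Sigma^\pm$ contains it. A pointed cone which is not a ray has an extreme ray different from that of $\chi$. By Lemma 7 we can remove such rays one at a time, until only the ray of $\chi$ remains. One more application of the lemma then says that the maps $k_x^{-1}$ are uniformly smooth local diffeomorphisms. The total loss of regularity is arbitrarily small. Hence, for every $s<r$, the restriction of $h_x$ to each $\mathfrak h_\lambda$ is a uniformly $C^s$ immersion.

Each of the nilpotent algebras belonging to $\Sigma^\pm$ has a basis of vectors from the spaces $\mathfrak h_\lambda$ whose initial segments span subalgebras: order the exponents by decreasing $|\lambda(a_0)|$. Apply Journé's criterion successively along this flag. It shows that the transverse coordinates of $\phi p$ are uniformly $C^s$ along the orbits of both nilpotent groups. They are locally constant along $Z$-orbits, so one more application shows that the $h_x$ are uniformly $C^s$.

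The set of $(x,v)\in Y\times\mathfrak m$ with $Dh_x(0)v=0$ is closed, and it is $A$-invariant by (1). Suppose that it contained a pair with $v\neq0$. Iterate an element of $A$ which separates the exponents, and normalize. In the limit we obtain such a pair with $v\ne0$ in a single $\mathfrak h_\lambda$, which is impossible. So $h_x$ is a $C^s$ diffeomorphism near $0$. This proves the theorem for $s<r$, and for $r=\infty$.

**Step 7: The case $s=r$.** Let $r$ be finite and not exceptional, and put $\nu=\lceil r\rceil$. Write $\Delta_vh=\sum_{i=0}^\nu(-1)^i\binom\nu i h(iv)$, and set
$$R(x,v)=Dh_x(0)^{-1}\Delta_vh_x\in\mathfrak m .$$
By Step 6, $R(x,v)=O(|v|^s)$ for all $s<r$. We will improve this to $s=r$ for $v\in\mathfrak h_\lambda$.

Let $T$ be the Taylor polynomial of $h_x$ of degree $\nu-1$, and let $P$ be uniformly $C^r$. Since $h_x-T=O(|v|^s)$ with $s$ as close to $r$ as we like,
$$P(h_x(v))=P(T(v))+DP(0)\big(h_x(v)-T(v)\big)+O(|v|^r).$$
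Also $\Delta_vT=0$ and $\Delta_v(P\circ T)=O(|v|^r)$. Hence
$$\Delta_v(P\circ h_x)=DP(0)\,\Delta_vh_x+O(|v|^r). \tag{6}$$
By (1), for any fixed $b\in A$,
$$R(bx,\operatorname{Ad}b\;v)=\operatorname{Ad}b\;R(x,v)+O(|v|^r).$$

Let $v\in\mathfrak h_\lambda$, and let $R_\mu$ be the $\mathfrak h_\mu$-component of $R$. Since $\mu\ne r\lambda$, there is $b\in A$ with
$$\|\operatorname{Ad}b^{-1}|_{\mathfrak h_\mu}\|\;\|\operatorname{Ad}b|_{\mathfrak h_\lambda}\|^{s}\le\tfrac12$$
for all $s\le r$ close to $r$. As long as the iterates of $v$ stay small, iteration gives
$$R_\mu(x,v)=\operatorname{Ad}b^{-n}R_\mu(b^nx,\operatorname{Ad}b^nv)+O(|v|^r),$$
uniformly in $n$.

If the iterates always stay small, the first term is $O(2^{-n}|v|^s)$ and tends to $0$. Otherwise, stop when $|\operatorname{Ad}b^nv|$ reaches a fixed size. Then $R_\mu(b^nx,\operatorname{Ad}b^nv)=O(|\operatorname{Ad}b^nv|^r)$, so the first term is $O(|v|^r)$. In both cases $R_\mu(x,v)=O(|v|^r)$.

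By (6), this bound does not depend on the chart. Since $r$ is not an integer, the finite difference characterization of Hölder spaces shows that the transverse coordinates of $\phi p$ are uniformly $C^r$ along the one-parameter subgroups from each $\mathfrak h_\lambda$. Journé's criterion, used as in Step 6, completes the proof. $\diamond$

### 2.3 Proofs of the corollaries

#### 2.3.1 Proof of Corollary 2

Let $a$ be a normally hyperbolic element of $\rho$. Consider the flow of $a$ under the perturbed action, or the flow of the projection of its generator to $T\mathcal R$. By [HPS, Theorem 7.1], applied as in [KS97, §2.2.3, Step 1], this flow is normally hyperbolic to $\mathcal R$, and there is an orbit equivalence $\phi$ close to the identity. Theorem 1 applies to $\phi$.

Choose a smooth family of small discs $N_x$ normal to $\mathcal O$. Let $\phi'(x)$ be the point where $N_x$ meets the plaque of $\mathcal R$ through $\phi(x)$. By transversal smoothness and the implicit function theorem, $\phi'$ is $C^s$. Its derivative is invertible along $\mathcal O$ and on the normal bundle. So $\phi'$ is a covering homotopic to the identity, hence a diffeomorphism. $\diamond$

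#### 2.3.2 Proof of Corollary 3

By the Franks–Manning theorem, $\alpha$ is topologically conjugate to its affine linearization [RW, §2.2]. The hypothesis is equivalent to the existence of a subgroup $\mathbb Z^2$ whose nontrivial elements act ergodically [RW, §2.5]. So it survives passing to finite covers and to subgroups of finite index. We may therefore assume that the linearization acts by automorphisms of a nilmanifold $N/\Lambda_N$, and that its suspension is $H/\Lambda$ with $H=\mathbb R^k\ltimes N$.

Suppose that $H/D$ is a rank one factor. Then $(D\cap N)^0$ is a proper, rational, $\mathbb Z^k$-invariant subgroup of $N$. The quotient by $(D\cap N)^0[N,N]$ gives a nontrivial torus factor whose exponents lie on a line. On an irreducible quotient of this torus, $\mathbb Z^k$ acts by units of a number field whose logarithmic images lie on a line. That action is virtually cyclic, contrary to the hypothesis.

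So Theorem 1 applies to the two suspensions. The map induced on the transversal $N/\Lambda_N$ is the conjugacy itself. $\diamond$

#### 2.3.3 Proof of Corollary 4

We may assume that $s$ is not an integer. In a flow box of $\alpha$, the transverse coordinate of $\phi$ is $C^s$, and its $\mathbb R^k$-coordinate is continuous. Approximate the latter by smooth functions, and patch the corrections with a partition of unity. This gives a $C^s$ map $\phi_1(x)=\alpha(u(x))\phi(x)$, with $u$ continuous.

Then $\phi_1(\rho(a)x)=\alpha(c(a,x))\phi_1(x)$ for a $C^s$ cocycle $c$. By [KS94, Theorem 2.9], Hölder cocycles over standard actions are Hölder cohomologous to constant ones. Thus
$$c(a,x)=Ta+v(\rho(a)x)-v(x)$$
with $T$ linear and $v$ Hölder.

The function $v$ is $C^s$ along orbits. On a stable leaf of an Anosov element $a$,
$$v(y)-v(x)=-\sum_{j\ge0}\big(c(a,\rho(ja)y)-c(a,\rho(ja)x)\big),$$
and the series converges in $C^s$. The same argument applies on unstable leaves, so $v$ is $C^s$ by Journé's criterion.

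The map $\phi_2(x)=\alpha(-v(x))\phi_1(x)$ satisfies $\phi_2\,\rho(a)=\alpha(Ta)\,\phi_2$. The linear map $T$ is at bounded distance from the lift of $\phi$ to the universal cover of an orbit. That lift is a homeomorphism of $\mathbb R^k$, so $T$ is invertible. Hence $\phi_2$ is a $C^s$ covering homotopic to $\phi$, and so a diffeomorphism. $\diamond$

#### 2.3.4 The hypotheses of Katok and Spatzier

Assume the hypotheses of [KS97, Theorem 1], and let $\chi$ be an exponent of a rank one factor $H/D$. They provide $a\in\ker\chi$ whose ergodic components contain almost every coarse Lyapunov leaf of $\chi$.

By semisimplicity, $\exp(ta)$ acts on $H/D$ with bounded derivatives. Together with $K$ it generates a compact group $T$ of diffeomorphisms commuting with $A$. Continuous $T$-invariant functions are constant on the leaves just mentioned. So the vector fields from $\mathfrak h_\chi$ are tangent to the $T$-orbits.

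The tangent spaces of these orbits are spanned by $A$-invariant vector fields. By Poincaré recurrence, at almost every point none of their nonzero vectors is exponentially contracted by a given element of $A$. Hence the fields from $\mathfrak h_\chi$ vanish on $H/D$, a contradiction.

## 3 Density along Lyapunov hyperplanes

We now prove Proposition 6. We fiber $Y$ by nilmanifolds over a quotient of a reductive group; compare [BM]. In the base we use exponential mixing. In the fiber we use a Diophantine estimate and the theorem of Green and Tao, an idea taken from [GS]. Let $\ell\subset\mathfrak a^*$ be a line containing the exponents that vanish at $a$.

**Step 1: The fibration.** Let $V$ be a subquotient of the $H$-module $\mathfrak h$, or its complexification. Let $V^+$ and $V^-$ be the sums of its weight spaces with $\lambda(a)>0$ and $\lambda(a)<0$. Write $HV^\pm$ for the submodules they span.

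A finite dimensional $\Lambda$-module defines a flat bundle over $Y$, on which $\exp(ta)$ acts. Call the module *tame* if the norms of these bundle maps grow uniformly subexponentially as $t\to+\infty$. This property depends only on the composition factors of the module. The next lemma holds for any element of $\mathfrak a$ in the role of $a$.

**Lemma 8.** *Let $E\subset V$ be a $\Lambda$-submodule. Then $V/E$ is tame if and only if $E\supset HV^+$. If $V/E$ is tame and $\Lambda$ preserves a lattice in it, then also $E\supset HV^-$.*

*Proof.* The fiber over $g\Lambda$ is $V/gE$. If $E\supset HV^+$, it is spanned by weight spaces with $\lambda(a)\le0$, so the growth is polynomial. Conversely, suppose that $V/E$ is tame and $v\in V^+$. Write $v=\exp(ta)\big(\exp(-ta)v\big)$. The class of $v$ in $V/gE$ then has norm at most $e^{o(t)}e^{-ct}$, so it vanishes. Finally, an invariant lattice bounds the determinants of the bundle maps from below. Then $V/E$ is tame for $-a$ as well. $\diamond$

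We use two theorems on a lattice $\Lambda$ in a connected Lie group, due to Auslander, Wang and Mostow; see [Mo] and [Ge].

* The projection of $\Lambda$ to the largest center-free semisimple quotient without compact factors is a lattice.
* If there is no nontrivial compact connected semisimple normal subgroup, then $\Lambda$ meets the nilradical in a lattice.

Let $\mathfrak n$ be the ideal generated by the nonzero weight spaces of the radical. It lies in the nilradical $\mathfrak n^*$. The radical of $\mathfrak h/\mathfrak n$ is a solvable ideal contained in the image of $\mathfrak h_0$. It therefore commutes with that image, and for reasons of weight with every other $\mathfrak h_\lambda$. So it is central.

Consequently the rational subspace $\sum_{g\in\Lambda}(\operatorname{Ad}g-1)\mathfrak n^*$ is contained in $\mathfrak n$. The quotient of $\mathfrak n^*$ by this subspace is a trivial $\Lambda$-module, so by Lemma 8 the subspace equals $\mathfrak n$. Thus $\Lambda$ meets $N=\exp\mathfrak n$ in a lattice, and $Y$ fibers over
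$$Y_0=H_0/\Lambda_0,\qquad H_0=H/N=G\times W .$$
Here $G$ is semisimple without compact factors, and $W$ is the product of a compact semisimple group and a vector group. The image of $Z$ contains $W$, and $Q$ is the preimage of $G$.

**Step 2: The base.** The projection of $\Lambda$ to $\operatorname{Ad}G$ is commensurable with a product of irreducible lattices in groups $G_j$. Each $G_j$ gives a factor of $Y$, whose exponents cannot lie on a line. So $G_j$ has real rank at least two, and $a$ has a nonzero exponent in it.

The identity component of the closure of $G\Lambda_0$ has the form $G\times W'$. It meets $\Lambda_0$ in a cocompact lattice $\Lambda'$ whose projection to $W'$ is dense. We first show that $(G\times W')/\Lambda'$ is a quotient of a semisimple group with finite center.

The projection $\Gamma'$ of $\Lambda'$ to $G$ is a cocompact lattice, and it has finite abelianization. To see this, take a homomorphism $\Gamma'\to\mathbb R$. Integrating the induced cocycle over $G/\Gamma'$ gives a continuous homomorphism $G\to\mathbb R$, necessarily trivial, which agrees with the given one on the central elements of $\Gamma'$. So the given homomorphism factors through a lattice in $\operatorname{Ad}G$. It is then trivial by Margulis' normal subgroup theorem [Ma].

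The discrete group $\Lambda'\cap W'$ is central in $W'$, because the projection of $\Lambda'$ is dense. The connected abelian group $W'/[W',W'](\Lambda'\cap W')$ contains a dense image of $\Gamma'$, so it is trivial. Hence $W'$ is compact and semisimple.

Suppose that $(z,w)\in\Lambda'$ with $z$ central in $G$. Its commutators with $\Lambda'$ lie in the finite group $\Lambda'\cap W'$, so $w$ is central in $W'$. It follows that $\Lambda'$ contains a subgroup of finite index of the center of $G$, and we may divide by it.

We can now apply the following known result.

> Let $S$ be a connected semisimple Lie group with finite center. Let $\Lambda_S$ be a cocompact lattice with dense projection to the compact part of $S$. Suppose that its projection to the noncompact part is commensurable with a product of irreducible lattices in groups $G_j$ of real rank at least two. Then a one-parameter subgroup with a nonzero exponent in every $G_j$ is exponentially mixing on $S/\Lambda_S$, for smooth functions and with constants given by Sobolev norms.

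Indeed, by the arithmeticity and superrigidity theorems [Ma], $S/\Lambda_S$ is commensurable with a product of congruence quotients, the compact factors of $S$ being among the Galois conjugates. On each congruence quotient, every noncompact simple factor has a spectral gap [Cl]. The gap passes to finite covers by the Furman–Shalom lemma [KM, Lemma 3.1], and it implies exponential decay of correlations [KM, §3].

Let $a_G$ be the component of $a$ in $\mathfrak g$. Apply mixing to bump functions of radius $\eta$. We find that $\exp(ta_G)B(\bar x,\eta)$ is $\eta$-dense in $\overline{G\bar x}$ for $t\ge\kappa_0\log(1/\eta)$.

For a suitable metric, $W$ acts on $Y_0$ by isometries commuting with $G$. Any two closures of $G$-orbits differ by an element of a fixed compact subset of $W$. So $\kappa_0$ is independent of $\bar x$, and there is a compact set $Z_1\subset Z$ with the following property.

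$(*)$ *For $\bar x,\bar z\in Y_0$, small $\eta$ and $t\ge\kappa_0\log(1/\eta)$, there is $e\in Z_1$ such that $e\exp(ta)B(\bar x,\eta)$ is $\eta$-dense in $G\bar z$.*

**Step 3: The fiber.** Let $V=\mathfrak n/[\mathfrak n,\mathfrak n]$, with the lattice coming from $\Lambda\cap N$. We claim that *no nonzero integer covector vanishes on $HV^+$.*

Otherwise the smallest rational subspace $E$ containing $HV^+$ is a proper $\Lambda$-submodule. By Lemma 8 it also contains $HV^-$. Let $N_1$ and $N_0$ be the preimages in $N$ of $E$ and of $HV^++HV^-$. The subgroup $N_0$ is normal in $H$.

Let $\hat W$ be the preimage of $W$ in $H$. Since $\Lambda$ projects discretely to $G$, the group $\Lambda_W=\Lambda\cap\hat W$ is cocompact in $\hat W$. Let $D$ be the normalizer of the closed subgroup $\Lambda_WN_1$. It contains $\Lambda$.

All weights of $\hat W/N_0$ lie on $\ell$. Hence the normal subgroup generated by the $\exp\mathfrak h_\lambda$ with $\lambda\notin\ell$ centralizes $\hat W/N_0$, and so lies in $D$. The exponents of $H/D$ therefore lie on $\ell$. As there is no rank one factor, $H/D$ has no exponents at all. This means that $Q\subset D^0$.

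The connected group $D^0$ centralizes the discrete group $\Lambda_WN_1/N_1$. So it acts trivially on $N/N_1=V/E$. Since $N\subset D^0$, the group $\Lambda_W$ also acts trivially on $V/E$. Now $D^0\Lambda_W$ is open in $D$ and cocompact in $H$, so it has finite index in $D$. Thus $\Lambda$ acts on $V/E$ through a finite group. By Lemma 8, $E$ contains the submodule spanned by all nonzero weight spaces. By the definition of $\mathfrak n$ that submodule is $V$, a contradiction. The claim is proved.

Next, $HV^+$ is defined over $\overline{\mathbb Q}$. Indeed, its complexification is the smallest $\Lambda$-submodule of $V_{\mathbb C}$ with tame quotient. The composition factors of $V_{\mathbb C}$ are defined over $\overline{\mathbb Q}$, so this description is invariant under $\operatorname{Aut}(\mathbb C/\overline{\mathbb Q})$. Liouville's inequality and the claim now give
$$\|\xi|_{HV^+}\|\ge c|\xi|^{-q}$$
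for every nonzero integer covector $\xi$.

Consider the functions $(g,v)\mapsto\xi(g^{-1}v)-i$, with $i\in\mathbb Z$, on a small ball about $(1,0)$ in $H\times V^+$. They lie in a finite dimensional space of analytic functions, and their suprema are at least $c|\xi|^{-q}$. In such a space the set $\{|f|\le\varepsilon\sup|f|\}$ has measure at most $C\varepsilon^c$, uniformly in $f\neq0$ [Kl]. By the Borel–Cantelli lemma, there is a pair $(g,v)$ with
$$\operatorname{dist}(\xi(g^{-1}v),\mathbb Z)\ge c|\xi|^{-q'}\qquad\text{for all }\xi\ne0. \tag{7}$$

Lift $v$ to the unstable subspace of $a$ in $\mathfrak n$, and put $u=\exp v$. Let $Y_g$ be the fiber of $Y\to Y_0$ through $g\Lambda$.

The theorem of Green and Tao [GT, Theorem 2.9] says the following. If an orbit segment of length $L$ of a translation of a fixed nilmanifold is not $\eta$-equidistributed, then some nonzero horizontal character of size $O(\eta^{-C})$ takes the translation to within $O(\eta^{-C}/L)$ of an integer. With (7) this gives $q_1$ such that, for every $y\in Y_g$ and all small $\eta$,
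$$\{u^jy:0\le j\le\eta^{-q_1}\}\text{ is $\eta$-dense in }Y_g. \tag{8}$$

**Step 4: Combining base and fiber.** Let $\eta_1$ be a large fixed power of $\eta$. By $(*)$ there are $b_1=e_1\exp(t_1a)$, with $t_1=\kappa_0\log(1/\eta_1)$, and $x'\in B(x,C\eta_1)$ such that $b_1x'$ is within $C\eta_1$ of a point $y\in Y_g$.

Let $j\le\eta^{-q_1}$. The element $b_1^{-1}u^jb_1$ has size $O(je^{-ct_1})$, and $\operatorname{dist}(u^jb_1x',u^jy)=O(j^q\eta_1)$. If the power is large enough, both are less than $\eta/2$. By (8), $b_1B(x,\eta)$ is $2\eta$-dense in $Y_g$.

Apply $(*)$ again, from the base point of $Y_g$ to that of $z$. We get a single $b_2=e_2\exp(t_2a)$, with $t_2=\kappa_0\log(1/\eta)$, having the following property. For every $z'\in Qz$ there is a point $y_2$ within $C\eta$ of $Y_g$ such that $b_2y_2\in B(z',C\eta)$.

Choose $y_1\in b_1B(x,\eta)$ within $C\eta$ of $y_2$, and write $y_2=g_-g_+y_1$. Here $g_\pm$ have size $O(\eta)$, the element $g_+$ involves only weights with $\lambda(a)>0$, and $g_-$ involves only weights with $\lambda(a)\le0$. Then
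$$b_1^{-1}g_+y_1\in B(x,C\eta),\qquad b_2g_+y_1=(b_2g_-^{-1}b_2^{-1})\,b_2y_2\in B(z',Ct_2^q\eta).$$
Thus $b_2b_1B(x,\sqrt\eta)$ is $\sqrt\eta$-dense in $Qz$. Since $Z$ centralizes $A$, we have $b_2b_1=e_2e_1\exp((t_1+t_2)a)$. Replacing $\eta$ by $\eta^2$ proves Proposition 6. $\diamond$

## 4 Actions of class $C^1$

We prove Proposition 5. The perturbation varies slowly along a long tower, a device familiar from the study of centralizers of $C^1$ diffeomorphisms [BCW].

Use coordinates along a common eigenbasis $e_1,\dots,e_d$, and write $\rho(a)e_1=\zeta(a)e_1$. Let $|a|$ be the $\ell^1$ norm on $\mathbb Z^k$. Given $n$, choose a small ball $B$ about a point with trivial stabilizer, so that the sets $\rho(a)B$ with $|a|\le n+1$ are disjoint. Let $\Omega$ be their union.

Take a smooth function $v$ supported in $B$ with $\sup|\partial_1v|=1/2$. By squeezing $v$ in the direction $e_1$, we can make $v$ and the derivatives $\partial_iv$, $i\ge2$, as small as we like. Put
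$$u=\sum_{|a|\le n}\Big(1-\frac{|a|}n\Big)\zeta(a)^{-1}\,v\circ\rho(a),\qquad g(x)=x+u(x)e_1 .$$
Then $\sup|\partial_1u|=1/2$, while $u$ and its other first derivatives are as small as we like. So $g$ is a diffeomorphism supported in $\Omega$, and the derivatives of $g^{\pm1}$ are bounded independently of $n$.

For a standard generator $a$,
$$g\rho(a)g^{-1}=\rho(a)+(w_a\circ g^{-1})\,e_1,\qquad w_a=u\circ\rho(a)-\zeta(a)u .$$
The function $w_a$ is supported in $\Omega$. Its derivative $\partial_1w_a=\zeta(a)(\partial_1u\circ\rho(a)-\partial_1u)$ is $O(1/n)$, because the summands of $u$ have disjoint supports and neighboring weights differ by at most $1/n$. So $g\rho g^{-1}$ is $O(1/n)$-close to $\rho$ in $C^1$, although $\|Dg-I\|\ge1/2$ somewhere. The conjugacy close to the identity is unique, so this proves (b).

For (a), carry out the construction for a sequence $n_i$ with $\sum1/n_i$ small. Choose the balls successively, closer and closer to the fixed point $0$, so that the sets $\Omega_i$ have disjoint closures, avoid $0$, and shrink to $0$. Let $g$ be the homeomorphism equal to $g_i$ on $\Omega_i$ and to the identity elsewhere. For each generator $a$,
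$$g\rho(a)g^{-1}-\rho(a)=\sum_i(w_{a,i}\circ g_i^{-1})\,e_1 .$$
The series converges in $C^1$ to a function of small norm. So $g\rho g^{-1}$ is a $C^1$ action which is $C^1$-close to $\rho$.

The map $g$ is not $C^1$, since $Dg$ has no limit at $0$. Any other conjugacy differs from $g$ by a homeomorphism commuting with an Anosov automorphism, and such a homeomorphism is affine [W]. Hence no conjugacy is $C^1$. $\diamond$
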